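# Exponential equilibration with computable rates for weak solutions of the compressible Navier–Stokes–Fourier system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every weak solution, in the sense of Feireisl and Novotný, of the three-dimensional compressible Navier–Stokes–Fourier system in an insulated container converges exponentially fast to equilibrium. The data and the potential force may be arbitrarily large, vacuum is allowed, and no pointwise bound on density or temperature is assumed. The rate is computable and depends on the initial data only through their mass and energy.

The proof uses a constructive entropy method that resembles one for chemical reaction networks. The same general estimate gives global exponential stability of heat conducting rest states with a small temperature gradient, for gravity of any strength.

**Contents.** 1. Introduction and main results. 2. The general method. 3. Insulated containers. 4. Walls with prescribed temperature. 5. Summary, further applications and open problems.

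## 1. Introduction and main results

This paper concerns the speed at which a viscous, compressible and heat conducting gas comes to rest.

The gas fills a bounded domain $\Omega\subset\mathbb R^3$ of class $C^{2,\nu}$, scaled so that $|\Omega|=1$. Its density $\rho\ge0$, temperature $\theta>0$ and velocity $u$ satisfy
$$
\begin{aligned}
&\partial_t\rho+\operatorname{div}(\rho u)=0,\\
&\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p=\operatorname{div}\mathbb S+\rho\nabla F,\\
&\partial_t(\rho s)+\operatorname{div}\Big(\rho su-\frac{\kappa\nabla\theta}{\theta}\Big)=\Sigma:=\frac{\mathbb S:\nabla u}{\theta}+\frac{\kappa|\nabla\theta|^2}{\theta^2}.
\end{aligned}\tag{1.1}
$$
Here $F\in C^2(\overline\Omega)$ is a given potential and
$$
\mathbb S=\mu(\theta)\,\mathbb Du+\eta(\theta)\operatorname{div}u\,\mathbb I,\qquad \mathbb Du=\nabla u+\nabla u^\top-\tfrac23\operatorname{div}u\,\mathbb I.
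$$
We impose $u=0$ on $\partial\Omega$. The walls are either *insulated*, $\nabla\theta\cdot n=0$, or kept at a *prescribed temperature*.

The constitutive assumptions come from the large data existence theory [FN09]. We write $X\simeq Y$ if $cY\le X\le CY$ with positive constants.

- **(A1)** With $Z=\rho\theta^{-3/2}$ and $a>0$, the pressure, internal energy and entropy are
$$
p=\theta^{5/2}P(Z)+\tfrac a3\theta^4,\qquad \rho e=\tfrac32\theta^{5/2}P(Z)+a\theta^4,\qquad \rho s=\rho S(Z)+\tfrac{4a}3\theta^3 .
$$
Here $P\in C^1[0,\infty)\cap C^2(0,\infty)$, $P(0)=0$, $P'>0$ on $[0,\infty)$, and
$$
\lim_{Z\to\infty}\frac{P(Z)}{Z^{5/3}}=P_\infty>0,\qquad 0<-ZS'(Z)=\frac{5P(Z)-3ZP'(Z)}{2Z}\le C .
$$
- **(A2)** We have $\mu,\eta,\kappa\in C^1[0,\infty)$, $\mu'$ is bounded, and for some $\frac25<\alpha\le1$ and $\beta\ge3$,
$$
\mu\simeq1+\theta^\alpha,\qquad 0\le\eta\le C(1+\theta^\alpha),\qquad \kappa\simeq1+\theta^\beta .
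$$

The products $\rho e$ and $\rho s$ extend continuously to $\rho=0$, and $S$ decreases to a limit $S(\infty)\in[-\infty,\infty)$. For walls with prescribed temperature only, we add the hypotheses used in [FS23]:

- **(A3)** $\alpha=1$, $\beta>6$ and $S(\infty)=0$.

The mass, energy and entropy of a state are
$$
M=\int\rho,\qquad E=\int\Big(\tfrac12\rho|u|^2+\rho e-\rho F\Big),\qquad \mathcal S=\int\rho s,
$$
where unmarked integrals are over $\Omega$. An *equilibrium* is a pair of positive functions $\rho_\infty\in C^1(\overline\Omega)$, $\theta_\infty\in C^2(\overline\Omega)$ with
$$
\nabla p(\rho_\infty,\theta_\infty)=\rho_\infty\nabla F,\qquad \operatorname{div}\big(\kappa(\theta_\infty)\nabla\theta_\infty\big)=0. \tag{1.2}
$$
For insulated walls $\theta_\infty$ is constant. Otherwise its trace is the wall temperature.

Throughout, we put
$$
m=\frac{18}{10-\alpha},\qquad r=\frac{3m}{3-m}=\frac{18}{4-\alpha}>5 .
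$$
The next definition lists all the properties of weak solutions that we use.

**Definition 1.1.** A triple $(\rho,\theta,u)$ with $\rho\ge0$ and $\theta>0$ a.e. is a *weak solution* if, on bounded time intervals,
$$
\rho|u|^2,\ \rho e,\ \rho s\in L^\infty_tL^1_x,\qquad u\in L^1_tW^{1,m}_0,\qquad \log\theta,\ \theta^{\beta/2}\in L^2_tH^1,\qquad \Sigma\in L^1_{t,x},
$$
and the following hold.

1. The mass is constant. For $b(z)=z$, and for every $b\in C^1[0,\infty)$ with $b'$ compactly supported,
$$
\partial_tb(\rho)+\operatorname{div}(b(\rho)u)+(\rho b'(\rho)-b(\rho))\operatorname{div}u=0 \tag{1.3}
$$
holds against test functions in $C^1_c((0,\infty)\times\overline\Omega)$.
2. The momentum equation holds in distributions.
3. For insulated walls, with $E_0,S_0$ the energy and entropy of the initial data,
$$
E(t)=E_0,\qquad \mathcal S(t)\ge S_0,\qquad \frac{d}{dt}\mathcal S\ge\int\Sigma. \tag{1.4}
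$$
For prescribed temperature, $\theta=\theta_\infty$ on $\partial\Omega$ and
$$
\frac d{dt}\Big(E-\int\theta_\infty\rho s\Big)+\int\theta_\infty\Sigma\le\int\Big(\frac{\kappa\nabla\theta}\theta-\rho su\Big)\cdot\nabla\theta_\infty. \tag{1.5}
$$

Time derivatives are understood in distributions.

**Proposition 1.1** (Global weak solutions, [FN09, Theorem 3.1], see also [FPr10]). *Assume (A1) and (A2) with $\beta=3$. Let the data $\rho_0\ge0$, $\theta_0>0$, $u_0$ have positive mass, finite energy and $\rho_0s(\rho_0,\theta_0)\in L^1(\Omega)$. Then the insulated problem has a global weak solution.*

For prescribed wall temperature and under (A3), weak solutions are constructed in [CF22]; see also [FS23]. Our results do not depend on how a solution is obtained.

Let $g=e-\theta s+p/\rho$ and $H(\rho,\theta)=\rho e-\theta_\infty\rho s$. As in [FN12], the distance to equilibrium is measured by the relative entropy
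$$
\mathcal E=\int\Big(\tfrac12\rho|u|^2+\Gamma\Big),\qquad
\Gamma=H(\rho,\theta)-H(\rho_\infty,\theta_\infty)-g(\rho_\infty,\theta_\infty)(\rho-\rho_\infty). \tag{1.6}
$$
With $\Lambda(\theta)=\log\theta+\theta^{3/2}$, the corresponding dissipation is
$$
\mathcal D=\int\frac{\mathbb S:\nabla u}{\theta}+\int\big|\nabla\big(\Lambda(\theta)-\Lambda(\theta_\infty)\big)\big|^2. \tag{1.7}
$$
In both applications below, $\mathcal E$ is the sum of a non-increasing and a locally absolutely continuous function of time. We use its right-continuous representative on $[0,\infty)$.

**Earlier work.** Weak solutions of the insulated problem are known to tend to equilibrium; see Feireisl–Petzeltová [FPe07] and the monograph of Feireisl–Pražák [FPr10]. These proofs use compactness. To our knowledge, no rate has been obtained for these solutions.

Rates are known in more restrictive settings:

- Matsumura and Nishida [MN83] treat small smooth perturbations of equilibrium.
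- For a perfect gas on the torus, Villani [Vil09] obtains decay faster than any power, assuming uniform bounds on all derivatives and uniform positivity. Zhang and Zi [ZZ20] obtain exponential decay for regular solutions whose density and temperature stay bounded above and below. The kinetic counterparts [DV05, GMM17] also assume uniform regularity.
- For barotropic flow without external force, exponential decay of weak solutions was proved by Fang, Zi and Zhang [FZZ12] for bounded density, and by Peng, Shi and Wu [PSW21] without that bound.

Closest to our second theorem is the work of Feireisl, Lu and Sun [FLS24]. They prove convergence of all weak solutions with prescribed wall temperature when the stationary state is a small perturbation of a spatially homogeneous one.

**The method.** Our argument shares its aim with, and in part resembles, the scheme by which Fellner and Tang [FT17] prove entropy entropy-dissipation (EED) estimates for reaction-diffusion systems without $L^\infty$ bounds. That scheme has three parts:

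1. Large deviations are split off, so that the nonlinearities need only be expanded on a bounded range.
2. The conservation laws give sign relations, which yield a finite dimensional inequality.
3. States close to the boundary of the state space are shown to dissipate at a definite rate.

For (1.1) there is an additional obstacle. The dissipation vanishes for *every* density if $u=0$ and $\theta=\theta_\infty$, so it cannot dominate $\mathcal E$. We prove instead
$$
\boxed{\ \frac{d}{dt}\mathcal I+C_0\,\mathcal D\ge\lambda_0\,\mathcal E,\qquad |\mathcal I|\le C_0\,\mathcal E\ } \tag{1.8}
$$
for a corrector $\mathcal I=\int\rho u\cdot\Phi$.

Correctors built from an inverse divergence go back to the pressure estimates of Lions [Lio98] and are used in [FZZ12, PSW21, FLS24]. With a large force, the usual choice leaves an error of indefinite sign. Moreover, in an insulated container the pressure depends on an unknown mean temperature, whose time derivative is not controlled. Our field $\Phi$ represents the whole defect in the hydrostatic balance. It is evaluated at a temperature computed from the density through the conservation of energy.

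Below, *computable* means obtained by explicit operations from $F$, the constitutive functions, the stated parameters, and the geometric, Sobolev, Korn and Stokes constants of $\Omega$.

**Theorem 1.2** (Exponential convergence in an insulated container). *Assume (A1) and (A2). Let $M,E_0,S_0$ be the mass, energy and entropy of initial data as in Proposition 1.1. There is exactly one equilibrium with constant temperature, mass $M$ and energy $E_0$.*

*There are computable constants $\lambda_1=\lambda_1(M,E_0)>0$ and $C=C(M,E_0,S_0)$ such that every weak solution of the insulated problem with these data satisfies*
$$
\mathcal E(t)\le Ce^{-\lambda_1t}\,\mathcal E(0)\qquad\text{for all }t\ge0 .
$$
*Consequently, for a.e. $t>0$,*
$$
\|\rho-\rho_\infty\|_{L^{5/3}}^2+\|\rho u\|^2_{L^{5/4}}+\|\theta-\theta_\infty\|_{L^4}^4+\big|\{\rho\le\rho_\infty/2\}\big|\le Ce^{-\lambda_1t}\,\mathcal E(0).
$$

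In particular, the volume of the vacuum region decays exponentially.

**Theorem 1.3** (Global exponential stability of conducting rest states). *Assume (A1)–(A3) and let $K_0\ge1$. There are computable constants $\gamma_0,\lambda_2>0$ with the following property. Let $(\rho_\infty,\theta_\infty)$ be an equilibrium with*
$$
K_0^{-1}\le\rho_\infty,\theta_\infty\le K_0,\qquad \|\nabla\theta_\infty\|_{L^\infty}\le\gamma_0 .
$$
*Then every weak solution with wall temperature $\theta_\infty$ and mass $\int\rho_\infty$ satisfies*
$$
\mathcal E(t)\le Ce^{-\lambda_2t}\,\mathcal E(0)\qquad\text{for all }t\ge0.
$$
*The constant $C$ depends on the solution only through an upper bound for $\mathcal E(0)$. The constants $\gamma_0,\lambda_2$ do not depend on the solution.*

**Remark 1.1.** Theorem 1.3 covers every constant wall temperature. It also covers the Rayleigh–Bénard conduction state with conducting side walls and small heat flux. There $F$ is any multiple of $x_3$, and (1.2) is an ordinary differential system in $x_3$. Compared with [FLS24], the theorem allows arbitrarily strong stratification and gives a rate. It does not cover moving stationary states, which [FLS24] allows.

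Both theorems follow from one conditional statement. Fix $K\ge1$, an equilibrium and a compact interval $I$ such that
$$
K^{-1}\le\rho_\infty,\theta_\infty\le K,\qquad|\nabla\theta_\infty|\le1,\qquad 1\in I\subset[K^{-1},K]. \tag{1.9}
$$
Let $T\in C^1[0,\infty)$ be concave, with $T(z)=z$ for $z\le1$ and $T(z)=2$ for $z\ge3$. For $L\ge1$ put
$$
T_L(z)=LT(z/L),\qquad\hat\rho=T_L(\rho),\qquad h=\int\big(\rho^{5/3}-\hat\rho^{5/3}\big)\ge0 .
$$
The energy of a gas at rest with density $z$ and temperature $\sigma\theta_\infty$ is
$$
\mathcal U(z,\sigma)=\int\big(z\,e(z,\sigma\theta_\infty)-zF\big).
$$
It is strictly increasing in $\sigma$. Set $E_\infty=\mathcal U(\rho_\infty,1)$, and let $\tau[z]$ be the unique minimiser of $|\mathcal U(z,\sigma)-E_\infty|$ over $\sigma\in I$.

**Theorem 1.4** (EED estimate with corrector). *Assume (A1), (A2) and (1.9). Consider a weak solution of mass $M=\int\rho_\infty$ with $\mathcal E\le K$ on a time interval $(t_0,t_1)$. Suppose that:*

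*i) for each $\sigma\in I$ there is a density $0\le R_\sigma\le K$ of mass $M$ with $\nabla p(R_\sigma,\sigma\theta_\infty)=R_\sigma\nabla F$ and*
$$
\big(\mathcal U(R_\sigma,\sigma)-E_\infty\big)(\sigma-1)\ge K^{-1}(\sigma-1)^2; \tag{1.10}
$$

*ii) for each $L\ge2K$ and a.e. $t\in(t_0,t_1)$ with $\mathcal D\le K^{-1}$,*
$$
\big\|\Lambda(\theta)-\Lambda(\tau[\hat\rho]\,\theta_\infty)\big\|_{L^6}\le K\big(\sqrt{\mathcal D}+h\big). \tag{1.11}
$$

*Then there is a function $\mathcal I$ for which (1.8) holds on $(t_0,t_1)$, with computable constants $\lambda_0,C_0>0$ depending only on $K$, $\Omega$, $F$ and the constitutive functions.*

Assumption i) is the finite dimensional inequality of the method. It says that the hydrostatic states have positive heat capacity. Assumption ii) says that, at small dissipation, the density determines the temperature. In particular, a nearly frozen gas must dissipate.

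Section 2 proves Theorem 1.4. Sections 3 and 4 deduce Theorems 1.2 and 1.3. Section 5 discusses extensions and the questions that remain.

## 2. The general method

We assume (A1), (A2) and (1.9). Constants $c,C$ may depend on $K$, $\Omega$, $F$ and the constitutive functions. Dependence on $L$ is shown by a subscript. The following notation and facts are used throughout.

*Norms and averages.* We write $\|\cdot\|_k$ for the $L^k(\Omega)$ norm, $\|\cdot\|=\|\cdot\|_2$, $\overline f=\int f$ and $U=\|u\|_{W^{1,m}}$.

*Thermodynamic relations.* Assumption (A1) implies
$$
d(\rho e)=\theta\,d(\rho s)+g\,d\rho,\qquad \rho\,dg=dp-\rho s\,d\theta,\qquad \partial_\theta g=-\partial_\rho(\rho s). \tag{2.1}
$$
It also implies $P'(Z)\simeq1+Z^{2/3}$, and
$$
\begin{gathered}
\partial_\rho p\simeq\partial_\rho(\rho e)\simeq\theta+\rho^{2/3},\qquad p\simeq\rho e\simeq\rho\theta+\rho^{5/3}+\theta^4,\\
0\le\partial_\theta p\le\partial_\theta(\rho e),\qquad 4a\theta^3\le\partial_\theta(\rho e)\le C(\rho+\theta^3).
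\end{gathered}\tag{2.2}
$$
Since $S(Z)\le S(Z_0)+C\log^+(Z_0/Z)$, we have
$$
\rho s\le\rho S(Z_0)+CZ_0\theta^{3/2}+\tfrac{4a}3\theta^3\qquad\text{for every }Z_0>0. \tag{2.3}
$$

*Change of temperature.* Let $\ell=\Lambda(\theta)-\Lambda(\Theta)$. Each of $|\theta-\Theta|$, $|\log(\theta/\Theta)|$ and $|\theta^{3/2}-\Theta^{3/2}|$ is at most $|\ell|$. Hence, for $f\in\{p,\rho e,\rho s\}$,
$$
|f(\rho,\theta)-f(\rho,\Theta)|\le C\big((1+\rho)|\ell|+|\ell|^3\big), \tag{2.4}
$$
where $C$ depends on $\Theta$ only through an upper bound.

*Korn's inequality* (see [FN09]). For $u\in W_0^{1,m}$ we have $U\le C\|\mathbb Du\|_m$.

*The Stokes system* (see [AG94], [Gal11, Chapters III–IV]). Let $1<k<\infty$ and consider
$$
-\Delta w+\nabla\pi=f,\qquad\operatorname{div}w=\phi-\overline\phi,\qquad w|_{\partial\Omega}=0,\qquad\overline\pi=0 .
$$
For $\phi=0$ write $w=Vf$ and $\pi=\Pi f$. For $f=0$ write $w=\mathcal B\phi$. The operators
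$$
V:L^k\to W^{2,k},\qquad\Pi:L^k\to W^{1,k},\qquad\mathcal B:L^k\to W^{1,k}_0
$$
are bounded. Integration by parts gives
$$
\int f\cdot\mathcal B\phi=-\int\phi\,\Pi f,\qquad\int f\cdot V\psi=\int\nabla Vf:\nabla V\psi=\int\psi\cdot Vf. \tag{2.5}
$$

### 2.1. Preliminary estimates

The splitting in the first lemma is the decomposition into essential and residual sets of [FN09].

**Lemma 2.1** (Size of the relative entropy). *Let $\mathcal G=[\frac1{2K},2K]^2$. Then*
$$
\Gamma\simeq\begin{cases}|\rho-\rho_\infty|^2+|\theta-\theta_\infty|^2,&(\rho,\theta)\in\mathcal G,\\ 1+\rho e+|\rho s|,&(\rho,\theta)\notin\mathcal G.\end{cases} \tag{2.6}
$$
*For $L\ge2K$ and $\ell=\Lambda(\theta)-\Lambda(\theta_\infty)$,*
$$
c_L|\hat\rho-\rho_\infty|^2\le\Gamma\le C_L\big(|\hat\rho-\rho_\infty|^2+\rho^{5/3}-\hat\rho^{5/3}+\ell^2+|\ell|^3\big). \tag{2.7}
$$
*If $\mathcal E\le K$, then*
$$
\|\rho-\rho_\infty\|_{5/3}^2+\|\rho u\|_{5/4}^2+\|\theta-\theta_\infty\|_4^4+|\{\rho\le\rho_\infty/2\}|\le C\mathcal E. \tag{2.8}
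$$

*Proof.* By (2.1),
$$
\Gamma=\int_{\theta_\infty}^\theta\Big(1-\frac{\theta_\infty}y\Big)\partial_\theta(\rho e)(\rho,y)\,dy+\int_{\rho_\infty}^\rho(\rho-z)\frac{\partial_\rho p(z,\theta_\infty)}z\,dz .
$$
Both terms are nonnegative. With (2.2), this proves (2.6) on $\mathcal G$ and gives $\Gamma\ge c$ outside $\mathcal G$.

By (2.2) and (2.3), $\rho+(\rho s)^+\le\delta\rho e+C(\delta)$ for every $\delta>0$. Definition (1.6) then gives $\Gamma\ge c(\rho e+|\rho s|)-C$. Combined with $\Gamma\ge c$, this is the lower bound in (2.6) outside $\mathcal G$. The upper bound there is immediate from (1.6).

On $\mathcal G$ we have $\hat\rho=\rho$. Outside $\mathcal G$ we have $|\hat\rho-\rho_\infty|+|\ell|\ge c$ and, by Young's inequality,
$$
1+\rho e+|\rho s|\le C\big(1+\rho^{5/3}+\theta^4+|\log\theta|^{5/2}\big)\le C\big(1+\rho^{5/3}+|\ell|^3\big).
$$
Since $\hat\rho\le2L$, (2.7) follows. Finally, (2.8) follows from (2.6) and $\|\rho u\|_{5/4}^2\le\|\rho\|_{5/3}\int\rho|u|^2$. ∎

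**Lemma 2.2** (Velocity bounds). *If $\mathcal E\le K$, then*
$$
\|u\|_r+U\le C\big(\sqrt{\mathcal D}+\mathcal D\big),\qquad\int\rho|u|^2\le CU^2. \tag{2.9}
$$

*Proof.* By Sobolev's inequality and (2.8), $\|\theta\|_9^{3/2}=\|\theta^{3/2}\|_6\le C(1+\sqrt{\mathcal D})$. Moreover, $\mathbb S:\nabla u\ge\frac\mu2|\mathbb Du|^2$ and $\frac1m=\frac12+\frac{1-\alpha}{18}$. Korn's and Hölder's inequalities give
$$
U\le C\sqrt{\mathcal D}\,\|\theta\|_9^{(1-\alpha)/2}\le C\big(\sqrt{\mathcal D}+\mathcal D\big).
$$
To finish, use $W^{1,m}\subset L^r$ and $\int\rho|u|^2\le\|\rho\|_{5/3}\|u\|_5^2$. ∎

We also record a pointwise consequence of (A2):
$$
|\mathbb S|\le C(1+\theta)\Big(\frac{\mathbb S:\nabla u}{\theta}\Big)^{1/2}. \tag{2.10}
$$
The next two lemmas hold for every weak solution. We write $r'$ for the exponent conjugate to $r$.

**Lemma 2.3** (Transport of the truncated density). *Let $G\in C^1([0,2L]\times\overline\Omega)$ and $\varphi\in W^{1,r'}(\Omega)$. Then*
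$$
\frac d{dt}\int G(\hat\rho,x)\varphi=\int G\,u\cdot\nabla\varphi+\int\Big(u\cdot\nabla_xG+\big(G-\rho T_L'(\rho)\partial_zG\big)\operatorname{div}u\Big)\varphi. \tag{2.11}
$$
*The right side is bounded in modulus by $C_L\|G\|_{C^1}\|\varphi\|_{W^{1,r'}}U$.*

*Proof.* For $G=G_1(z)G_2(x)$ and smooth $\varphi$, this is (1.3) with $b=G_1\circ T_L$, tested with $G_2\varphi$. The bound follows from Hölder's inequality and the embeddings $W^{1,m}\subset L^r$ and $W^{1,r'}\subset L^{m'}$. The general case follows by approximating $G$ in $C^1$ by polynomials and $\varphi$ by smooth functions. ∎

The integrated form of (2.11) holds between any two Lebesgue points of $t\mapsto\rho(t)\in L^1(\Omega)$, simultaneously for all $G$ and $\varphi$.

**Lemma 2.4** (Admissible test fields). *Suppose that, locally in time, $\Psi\in L^\infty_tW^{1,k}_0$ for all $k<\infty$, $\operatorname{div}\Psi\in L^\infty_{t,x}$ and $\partial_t\Psi\in L^1_tL^r_x$. Then*
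$$
\frac d{dt}\int\rho u\cdot\Psi=\int\rho u\cdot\partial_t\Psi+\int(\rho u\otimes u-\mathbb S):\nabla\Psi+\int\big(p\operatorname{div}\Psi+\rho\nabla F\cdot\Psi\big). \tag{2.12}
$$

*Proof.* We have $\rho u\in L^\infty_tL^{5/4}_x$ and $p\in L^\infty_tL^1_x$. By $r>5$ and (2.10), the tensor $\rho u\otimes u-\mathbb S$ lies in $L^1_tL^{k'}_x$ for some finite $k>3$.

First let $\Psi$ be independent of time. Choose uniformly bounded $\phi_n\in C_c^\infty(\Omega)$ of mean zero with $\phi_n\to\operatorname{div}\Psi$ a.e. The fields $\Psi+\mathcal B(\phi_n-\operatorname{div}\Psi)$ have divergence $\phi_n$ and tend to $\Psi$ in $W^{1,k}_0$.

Each $\phi_n$ is the divergence of a $C_c^\infty$ field, and solenoidal $C_c^\infty$ fields are dense among solenoidal $W^{1,k}_0$ fields [Gal11, Chapter III]. So there are $\Psi_n\in C_c^\infty$ with $\operatorname{div}\Psi_n=\phi_n$ and $\Psi_n\to\Psi$ in $W^{1,k}$. We pass to the limit in the momentum equation, using dominated convergence in the pressure term.

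By superposition, (2.12) now holds for time mollifications of a general $\Psi$. As the mollification is removed, the gradients converge boundedly in $L^k$ for a.e. time, the divergences converge weakly-$*$ in $L^\infty$, and the time derivatives converge in $L^1_tL^r_x$. This proves (2.12). ∎

### 2.2. A constructive proof of the EED estimate

We first show that a small hydrostatic defect, together with the correct mass, forces a density to be close to the hydrostatic one. The force need not be small.

Let $\Omega_\varepsilon=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)>\varepsilon\}$. For $\varepsilon\le\varepsilon_0(\Omega)$, these sets are uniformly bi-Lipschitz images of $\Omega$, and $|\Omega\setminus\Omega_\varepsilon|\le C\varepsilon$. Thus there is a constant $C_S$, independent of $\varepsilon$, such that
$$
\|\phi\|_{L^6(\Omega_\varepsilon)}\le C_S\|\nabla\phi\|_{L^2(\Omega_\varepsilon)} \tag{2.13}
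$$
whenever $\phi$ vanishes on at least half of $\Omega_\varepsilon$. The next proof combines Moser's logarithmic substitution [Mos61] with a splitting of the domain by Chebyshev's inequality, similar to one in [FT17].

**Lemma 2.5.** *Let $y\in H^1(\Omega_\varepsilon)$ satisfy $|\nabla y|\le B|y|+j$, with a constant $B\ge0$ and $0\le j\in L^2(\Omega_\varepsilon)$. Then, with all norms taken on $\Omega_\varepsilon$,*
$$
\min\{\|y^+\|,\|y^-\|\}\le C(B,C_S)\|j\| .
$$

*Proof.* One of $y^\pm$, call it $Y$, vanishes on at least half of $\Omega_\varepsilon$. It satisfies $|\nabla Y|\le BY+j$. For $\delta>\|j\|$, the gradient of $\log(1+Y/\delta)$ has $L^2$ norm at most $B+1$. By (2.13), for every $n>0$,
$$
|\{Y>n\delta\}|^{1/6}\le\omega_n:=\frac{C_S(B+1)}{\log(1+n)} .
$$
Splitting the domain at the level $n\delta$ gives
$$
\|Y\|\le n\delta+\omega_n^2\|Y\|_6\le n\delta+\omega_n^2C_S(B\|Y\|+\delta).
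$$
Choose $n$ with $\omega_n^2C_SB\le\frac12$, and let $\delta\downarrow\|j\|$. ∎

For a bounded density $z$ and a temperature field $\Theta$, define the *hydrostatic defects*
$$
q[z,\Theta]=p(z,\Theta)-\overline{p(z,\Theta)}-\Pi(z\nabla F),\qquad v[z]=V(z\nabla F). \tag{2.14}
$$
By uniqueness for the Stokes system, both vanish if $\nabla p(z,\Theta)=z\nabla F$.

**Lemma 2.6** (Stability of hydrostatic balance). *Let $K^{-2}\le\Theta\le K^2$ and $0\le z,R\le2L$, and suppose that $\nabla p(R,\Theta)=R\nabla F$. Then*
$$
\|z-R\|\le C_L\Big(\|q[z,\Theta]\|+\|\nabla v[z]\|+|\overline z-\overline R|\Big).
$$

*Proof.* Write $q,v$ for the defects of $z$. Put
$$
w=p(z,\Theta)-p(R,\Theta),\qquad f=(z-R)\nabla F,\qquad y=\overline w+\Pi f .
$$
By (2.2), $z-R=\chi w$ with $c_L\le\chi\le C$. Thus $|f|\le B|w|$ with $B=C\|\nabla F\|_\infty$. Since the defects of $R$ vanish,
$$
w=y+q,\qquad\nabla y=f+\Delta v,\qquad\|y\|_{H^1}\le C\|w\|. \tag{2.15}
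$$
From $\|y\|\le\|y\|_1^{2/5}\|y\|_6^{3/5}$ and Young's inequality we obtain $\|w\|\le C(\|w\|_1+\|q\|)$.

The identity $\int\chi w=\overline z-\overline R$ bounds each of $\|w^\pm\|_1$ by $C_L$ times the sum of the other and $|\overline z-\overline R|$. Therefore
$$
\|w\|\le C_L\Big(\min_\pm\|w^\pm\|_1+\|q\|+|\overline z-\overline R|\Big). \tag{2.16}
$$

Let a subscript $\varepsilon$ denote standard mollification at scale $\varepsilon$. On $\Omega_\varepsilon$, (2.15) gives $|\nabla y_\varepsilon|\le B|y_\varepsilon|+j$, where
$$
j=B\big(|y|_\varepsilon-|y_\varepsilon|\big)+B|q|_\varepsilon+|\Delta v_\varepsilon| .
$$
Both $y_\varepsilon-y$ and $|y|_\varepsilon-|y|$ have $L^2(\Omega_\varepsilon)$ norm at most $\varepsilon\|\nabla y\|$. Hence
$$
\|j\|_{L^2(\Omega_\varepsilon)}\le C\big(\varepsilon\|w\|+\|q\|+\varepsilon^{-1}\|\nabla v\|\big).
$$
We apply Lemma 2.5 to $y_\varepsilon$. Since $\|w-y_\varepsilon\|_{L^2(\Omega_\varepsilon)}\le\|q\|+C\varepsilon\|w\|$ and $\|w\|_{L^1(\Omega\setminus\Omega_\varepsilon)}\le C\sqrt\varepsilon\,\|w\|$, we find
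$$
\min_\pm\|w^\pm\|_1\le C\big(\sqrt\varepsilon\,\|w\|+\|q\|+\varepsilon^{-1}\|\nabla v\|\big),
$$
with $C$ independent of $\varepsilon$. Insert this in (2.16), and choose $\varepsilon$ so small that the term in $\|w\|$ is absorbed. The claim follows from $|z-R|\le C|w|$. ∎

We need two properties of $\tau$. By (2.2), $\partial_\sigma\mathcal U\ge c$ on $I$. By the definition of $\tau$, we have $\mathcal U(z,\tau[z])\le E_\infty$ unless $\tau[z]=\min I$, and $\mathcal U(z,\tau[z])\ge E_\infty$ unless $\tau[z]=\max I$. This gives the sign relation
$$
\big(\mathcal U(z,\tau[z])-E_\infty\big)(\tau[z]-1)\le0. \tag{2.17}
$$
If $\tau[z_1]>\tau[z_2]$, it also gives $\mathcal U(z_1,\tau[z_1])\le\mathcal U(z_2,\tau[z_2])$. Subtracting $\mathcal U(z_1,\tau[z_2])$, we obtain
$$
|\tau[z_1]-\tau[z_2]|\le C\max_{\sigma\in I}|\mathcal U(z_1,\sigma)-\mathcal U(z_2,\sigma)|. \tag{2.18}
$$

For $L\ge2K$ we now set
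$$
\tau=\tau[\hat\rho],\qquad\hat p=p(\hat\rho,\tau\theta_\infty),\qquad q=q[\hat\rho,\tau\theta_\infty],\qquad v=v[\hat\rho],
$$
and define
$$
\Phi=\mathcal Bq+v,\qquad\mathcal I=\int\rho u\cdot\Phi,\qquad\mathcal J=\int\big(p(\rho,\theta)\operatorname{div}\Phi+\rho\nabla F\cdot\Phi\big).
$$
Note that $\operatorname{div}\Phi=q$ is bounded. For $\hat\rho=\rho_\infty$ we have $\tau=1$ and $\Phi=0$. So (2.18), the Stokes estimates and (2.7) imply
$$
\|\Phi\|_{W^{1,k}}\le C_{L,k}\|\hat\rho-\rho_\infty\|_k\le C_{L,k}\,\mathcal E^{1/k},\qquad2\le k<\infty. \tag{2.19}
$$

The following inequality holds at a fixed time and makes no use of the evolution equations.

**Lemma 2.7.** *Under the assumptions of Theorem 1.4, there is a computable $L\ge2K$ such that, for a.e. $t\in(t_0,t_1)$,*
$$
\mathcal J+C_L\mathcal D\ge c_L\,\mathcal E .
$$

*Proof.* We have $|\mathcal J|\le C_L$ and $\mathcal E\le K$. The claim is therefore immediate if $\mathcal D>K^{-1}$, and we assume $\mathcal D\le K^{-1}$. By (2.8), $h\le\int\rho^{5/3}\le C$.

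**Step 1 (Splitting off large densities).** By (2.5),
$$
\int\big(\hat p\,q+\hat\rho\nabla F\cdot\Phi\big)=\|q\|^2+\|\nabla v\|^2 .
$$
Hence $\mathcal J=\|q\|^2+\|\nabla v\|^2+J_1+J_2+J_3$, where
$$
J_1=\int\big(p(\rho,\theta)-p(\hat\rho,\theta)\big)q,\qquad J_2=\int(\rho-\hat\rho)\nabla F\cdot\Phi,\qquad J_3=\int\big(p(\hat\rho,\theta)-\hat p\big)q .
$$
The first two integrands are supported in $\{\rho>L\}$, where $\hat\rho\ge L$. We have $\overline{\hat p}\le C$ and $\|\Pi(\hat\rho\nabla F)\|_\infty\le CL$. Thus $q\ge cL^{5/3}$ on that set once $L$ is large, and (2.2)gives
$$
J_1\ge cL^{5/3}h .
$$
Next, $\|\Phi\|_\infty\le C\|\Phi\|_{W^{1,4}}\le CL^{5/3}$ and $\int(\rho-\hat\rho)\le L^{-2/3}h$. Therefore $|J_2|\le CLh$.

Finally, $\|\hat\rho\|_3\le(4L^2M)^{1/3}$. By (2.4), (1.11) and the boundedness of $\sqrt{\mathcal D}+h$,
$$
|J_3|\le CL^{2/3}\big(\sqrt{\mathcal D}+h\big)\|q\|\le\tfrac12\|q\|^2+CL^{4/3}(\mathcal D+h).
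$$
The constants in these three bounds do not depend on $L$. Since $\frac53>\frac43$, we can fix $L$ so large that
$$
\mathcal J+C_L\mathcal D\ge\tfrac12X^2,\qquad X^2:=\|q\|^2+\|\nabla v\|^2+h. \tag{2.20}
$$

**Step 2 (Use of the conservation laws).** Conservation of mass gives $|\int\hat\rho-M|\le h\le CX$. Lemma 2.6 with $\Theta=\tau\theta_\infty$ and $R=R_\tau$ yields $\|\hat\rho-R_\tau\|\le C_LX$. By (1.10) and (2.17),
$$
K^{-1}(\tau-1)^2\le\big(\mathcal U(R_\tau,\tau)-\mathcal U(\hat\rho,\tau)\big)(\tau-1)\le C_LX\,|\tau-1| .
$$
Thus $|\tau-1|\le C_LX$.

**Step 3 (Return to the relative entropy).** By Step 2, $\|q[\hat\rho,\theta_\infty]\|\le C_LX$. Lemma 2.6 with $\Theta=\theta_\infty$ and $R=\rho_\infty$, together with (1.11), gives
$$
\|\hat\rho-\rho_\infty\|\le C_LX,\qquad\|\Lambda(\theta)-\Lambda(\theta_\infty)\|_6\le C_L\big(\sqrt{\mathcal D}+X\big).
$$
The last norm is also bounded by a constant. Now (2.7) and (2.9) yield $\mathcal E\le C_L(\mathcal D+X^2)$. Combining this with (2.20) finishes the proof. ∎

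*Proof of Theorem 1.4.* Fix $L$ as in Lemma 2.7 and drop it from the constants. The bound $|\mathcal I|\le C\mathcal E$ follows from (2.8) and
$$
\|\Phi\|_5\le C\|\Phi\|_{H^1}\le C\sqrt{\mathcal E}.
$$

We next estimate $\partial_t\Phi$. Let $t'<t''$ be Lebesgue points of $\rho$. Apply Lemma 2.3 with $G=z\,e(z,\sigma\theta_\infty)-zF$ and $\varphi=1$. By (2.18),
$$
|\tau(t'')-\tau(t')|\le C\int_{t'}^{t''}U\,dt .
$$
For $\psi\in L^{r'}$, the identities (2.5) give
$$
\int\Phi\cdot\psi=-\int\hat p\,\Pi\psi+\int\hat\rho\,\nabla F\cdot(V\psi-\mathcal B\Pi\psi).
$$
The $W^{1,r'}$ norms of $\Pi\psi$ and of $\nabla F\cdot(V\psi-\mathcal B\Pi\psi)$ are at most $C\|\psi\|_{r'}$. Apply Lemma 2.3 with $G=p(z,\tau(t')\theta_\infty)$ and with $G=z$, and add the error caused by the change of $\tau$. This gives
$$
\|\Phi(t'')-\Phi(t')\|_r\le C\int_{t'}^{t''}U\,dt .
$$
Since $L^r$ is reflexive, $\Phi$ has a locally absolutely continuous representative with $\|\partial_t\Phi\|_r\le CU$. So Lemma 2.4 applies to $\Phi$.

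Let $\frac1k=\frac15-\frac1r$. By (2.8), (2.9) and (2.19),
$$
\Big|\int\rho u\cdot\partial_t\Phi\Big|+\Big|\int\rho u\otimes u:\nabla\Phi\Big|\le C\|\rho u\|_{5/4}\,U\,\big(1+\|\nabla\Phi\|_k\big)\le C\big(\sqrt{\mathcal E\mathcal D}+\mathcal D\big).
$$
By (2.6), $(1+\theta)^2\le C(1+\sqrt\Gamma)$. Thus (2.10) and (2.19) give
$$
\Big|\int\mathbb S:\nabla\Phi\Big|^2\le C\mathcal D\big(\|\nabla\Phi\|^2+\sqrt{\mathcal E}\,\|\nabla\Phi\|_4^2\big)\le C\mathcal D\mathcal E .
$$
Therefore (2.12) implies
$$
\frac d{dt}\mathcal I\ge\mathcal J-C\big(\sqrt{\mathcal E\mathcal D}+\mathcal D\big).
$$
Lemma 2.7 and Young's inequality give (1.8). ∎

**Corollary 2.8** (Exponential decay). *Suppose that (1.8) holds on $(t_0,t_1)$. Let $c_1>0$, and put $\epsilon=\min\{c_1,\frac12\}/C_0$ and $\lambda=\epsilon\lambda_0/3$. If*
$$
\frac d{dt}\mathcal E+c_1\mathcal D\le\frac{\epsilon\lambda_0}2\,\mathcal E\qquad\text{on }(t_0,t_1),
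$$
*then $\mathcal E(t)\le3e^{-\lambda(t-t_0)}\mathcal E(t_0)$ on that interval.*

*Proof.* The function $\mathcal L=\mathcal E-\epsilon\mathcal I$ lies between $\frac12\mathcal E$ and $\frac32\mathcal E$. It satisfies $\frac d{dt}\mathcal L\le-\frac{\epsilon\lambda_0}2\mathcal E\le-\lambda\mathcal L$. So $e^{\lambda t}\mathcal L$ agrees a.e. with a non-increasing function, and the claim follows from the right-continuity of $\mathcal E$. ∎

## 3. Insulated containers – Proof of Theorem 1.2

We first describe the equilibria, which gives assumption i) of Theorem 1.4. We then verify assumption ii). The existence of the equilibrium is known [FPr10]; we include the argument because we need the quantitative form (3.1).

**Lemma 3.1** (Hydrostatic states). *For each constant $\Theta>0$ there is exactly one positive density $\rho_\Theta$ of mass $M$ with $\nabla p(\rho_\Theta,\Theta)=\rho_\Theta\nabla F$. It satisfies $|\log(\rho_\Theta/M)|\le C/\Theta$.*

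*The energy $\mathsf E(\Theta)$ and entropy $\mathsf S(\Theta)$ of this state are $C^1$ functions with*
$$
\mathsf E'(\Theta)=\Theta\,\mathsf S'(\Theta)\ge4a\Theta^3. \tag{3.1}
$$
*There is exactly one $\theta_\infty>0$ with $\mathsf E(\theta_\infty)=E_0$.*

*Proof.* By (2.1), the hydrostatic equation is equivalent to
$$
g(\rho_\Theta,\Theta)=F+\xi(\Theta) \tag{3.2}
$$
with $\xi$ independent of $x$. Since $\partial_\rho g=\partial_\rho p/\rho\ge c\Theta/\rho$, the map $g(\cdot,\Theta)$ is an increasing bijection from $(0,\infty)$ onto $\mathbb R$. Hence the mass determines $\xi$ uniquely. The same lower bound shows that the oscillation of $\log\rho_\Theta$ is at most $C/\Theta$. The implicit function theorem gives $C^1$ dependence on $\Theta$.

Let $\dot\rho=\partial_\Theta\rho_\Theta$, so that $\int\dot\rho=0$. Equations (2.1) and (3.2) give $\mathsf E'=\Theta\mathsf S'$. Differentiating (3.2), multiplying by $\dot\rho$ and integrating, we get
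$$
\int\partial_\rho(\rho s)\dot\rho=-\int\partial_\theta g\,\dot\rho=\int\partial_\rho g\,\dot\rho^2\ge0 .
$$
Therefore $\mathsf S'\ge\int\partial_\theta(\rho s)\ge4a\Theta^2$, which proves (3.1).

It remains to show that $\mathsf E(0+)<E_0$. The function $\rho\mapsto\rho e(\rho,\Theta)-\Theta\rho s(\rho,\Theta)$ is convex with derivative $g$. By (3.2) and (3.1), for $\Theta\le1$,
$$
\mathsf E(\Theta)-\Theta\mathsf S(1)\le\mathsf E(\Theta)-\Theta\mathsf S(\Theta)\le\int\big(\rho_0e(\rho_0,\Theta)-\Theta\rho_0s(\rho_0,\Theta)-\rho_0F\big).
$$
As $\Theta\to0$, the right side tends to $\int(\frac32P_\infty\rho_0^{5/3}-\rho_0F)$, because $|S(Z)|\le C(1+|\log Z|)$. This limit is strictly less than $E_0$, since $\rho e$ is strictly increasing in $\theta$ and $\theta_0>0$. ∎

Put $\rho_\infty=\rho_{\theta_\infty}$. By (3.2) and the conservation of mass and energy,
$$
\mathcal E(t)=\theta_\infty\big(\mathsf S(\theta_\infty)-\mathcal S(t)\big). \tag{3.3}
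$$
Since $\Lambda'(\theta)^2\le C\kappa(\theta)/\theta^2$, (1.4) implies
$$
\frac d{dt}\mathcal E+c_1\mathcal D\le0,\qquad\mathcal E(t)\le\theta_\infty\big(\mathsf S(\theta_\infty)-S_0\big). \tag{3.4}
$$
Every state with positive temperature has entropy strictly larger than $MS(\infty)$. In particular, $S_0>MS(\infty)$.

In the next two lemmas, constants may depend on $M,E_0,S_0$. Define the mean temperature $\theta_*$ by $\Lambda(\theta_*)=\overline{\Lambda(\theta)}$. The Poincaré–Sobolev inequality gives
$$
\|\Lambda(\theta)-\Lambda(\theta_*)\|_6\le C\sqrt{\mathcal D}. \tag{3.5}
$$

**Lemma 3.2** (Cold states dissipate). *There are computable $\delta\in(0,1]$ and $0<\theta_-\le\theta_\infty\le\theta_+$ such that $\mathcal D\le\delta$ implies $\theta_-\le\theta_*\le\theta_+$.*

*Proof.* The upper bound follows from $\Lambda(\theta_*)\le\int(\theta+\theta^{3/2})\le C$. For $\mathcal D\le1$, (2.4) and (3.5) give
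$$
\int\rho s(\rho,\theta_*)\ge S_0-C\sqrt{\mathcal D}.
$$
On the other hand, (2.3) with $Z_0=\theta_*^{-1/2}$ gives
$$
\int\rho s(\rho,\theta_*)\le MS(\theta_*^{-1/2})+C\theta_*+\tfrac{4a}3\theta_*^3 .
$$
The right side is strictly increasing in $\theta_*$ and tends to $MS(\infty)$ as $\theta_*\to0$. Fix $S_*\in(MS(\infty),S_0)$. Choose $\delta$ with $C\sqrt\delta\le S_0-S_*$, and choose $\theta_-\le\theta_\infty$ at which the right side is at most $S_*$. ∎

**Lemma 3.3.** *With $I=[\theta_-/\theta_\infty,\theta_+/\theta_\infty]$, the assumptions of Theorem 1.4 hold on $(0,\infty)$ for a computable $K=K(M,E_0,S_0)$.*

*Proof.* For large $K$, (1.9) holds, and $\mathcal E\le K$ by (3.4). For i), take $R_\sigma=\rho_{\sigma\theta_\infty}$. By (3.1),
$$
\big(\mathsf E(\sigma\theta_\infty)-E_0\big)(\sigma-1)\ge a\theta_\infty^4(\sigma^4-1)(\sigma-1)\ge a\theta_\infty^4(\sigma-1)^2 .
$$

For ii), let $\mathcal D\le\delta$, so that $\sigma_*=\theta_*/\theta_\infty\in I$. The conservation of energy gives
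$$
\begin{aligned}
|\mathcal U(\hat\rho,\sigma_*)-E_0|\le{}&\tfrac12\int\rho|u|^2+\int|\rho e(\rho,\theta)-\rho e(\rho,\theta_*)|\\
&+\int|\rho e(\rho,\theta_*)-\hat\rho e(\hat\rho,\theta_*)|+\int|F|(\rho-\hat\rho).
\end{aligned}
$$
The first two terms are at most $C\sqrt{\mathcal D}$ by (2.9), (2.4) and (3.5). The last two are at most $Ch$ by (2.2). These constants are independent of $L\ge1$.

By the minimality of $\tau=\tau[\hat\rho]$ and the bound $\partial_\sigma\mathcal U\ge c$,
$$
c\,|\tau-\sigma_*|\le2\,|\mathcal U(\hat\rho,\sigma_*)-E_0|\le C\big(\sqrt{\mathcal D}+h\big).
$$
Together with (3.5), this proves (1.11) for large $K$. ∎

*Proof of Theorem 1.2.* Lemma 3.1 gives the equilibrium. By Lemma 3.3, Theorem 1.4, (3.4) and Corollary 2.8,
$$
\mathcal E(t)\le3e^{-\lambda t}\,\mathcal E(0),\qquad\lambda=\lambda(M,E_0,S_0).
$$
To remove $S_0$ from the rate, put $S_1=\mathsf S(\theta_\infty/2)$. This number lies in $(MS(\infty),\mathsf S(\theta_\infty))$ and depends only on $M$ and $E_0$.

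By (3.3) and the decay just proved, $\mathcal S\ge S_1$ after a computable time $t_*=t_*(M,E_0,S_0)$. We repeat the argument on $(t_*,\infty)$ with $S_1$ in place of $S_0$. Since $\mathcal E$ is non-increasing, we obtain
$$
\mathcal E(t)\le3e^{\lambda_1t_*}e^{-\lambda_1t}\,\mathcal E(0)\qquad\text{for all }t\ge0,
$$
with $\lambda_1=\lambda(M,E_0,S_1)$. The last assertion of the theorem follows from (2.8). ∎

## 4. Walls with prescribed temperature – Proof of Theorem 1.3

Here we take $I=\{1\}$, so that $\tau=1$. Assumption i) of Theorem 1.4 holds with $R_1=\rho_\infty$. Assumption ii) is Sobolev's inequality for $\Lambda(\theta)-\Lambda(\theta_\infty)\in H^1_0$.

The difficulty is that $\mathcal E$ need not decrease. We first derive its balance and then show that every solution enters a fixed sublevel set. In this section constants depend on $K_0$ but not on the solution, and $\gamma=\|\nabla\theta_\infty\|_\infty\le1$.

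Put
$$
\zeta=\log(\theta/\theta_\infty),\qquad W=\zeta+e^{\beta\zeta/2}-1\in H^1_0,\qquad\mathcal D_1=\int\frac{\mathbb S:\nabla u}\theta+\|\nabla W\|^2,
$$
where $e^{(\cdot)}$ is the exponential function. We have $\Lambda(\theta)-\Lambda(\theta_\infty)=\zeta+\theta_\infty^{3/2}(e^{3\zeta/2}-1)$, whose gradient is bounded by $C(|\nabla W|+|W|)$. By (A3), also $\mu/\theta\ge c$ and $\theta^3\le C(1+|W|)$. Hence
$$
\mathcal D+\|u\|_{H^1}^2\le C\mathcal D_1,\qquad\|\theta^3\|_6^2\le C(1+\mathcal D_1). \tag{4.1}
$$
Since $S(\infty)=0$, (2.3) gives
$$
0\le\rho s\le C(1+\rho+\theta^3). \tag{4.2}
$$

**Lemma 4.1** (Relative entropy balance). *Let $s_\infty=s(\rho_\infty,\theta_\infty)$. If $\gamma$ is sufficiently small, then*
$$
\frac d{dt}\mathcal E+c\,\mathcal D_1\le\gamma\int|\rho(s-s_\infty)|\,|u|. \tag{4.3}
$$

*Proof.* By (2.1) and (1.2), $\nabla\big(g(\rho_\infty,\theta_\infty)-F\big)=-s_\infty\nabla\theta_\infty$. We test the continuity equation with $g(\rho_\infty,\theta_\infty)-F$ and subtract the result from (1.5). This gives
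$$
\frac d{dt}\mathcal E+\int\frac{\theta_\infty}\theta\,\mathbb S:\nabla u+\int\kappa(\theta)\big(\theta_\infty|\nabla\zeta|^2+\nabla\theta_\infty\cdot\nabla\zeta\big)\le-\int\rho(s-s_\infty)\,u\cdot\nabla\theta_\infty .
$$
By (1.2), $\int\kappa(\theta_\infty)\nabla\theta_\infty\cdot\nabla\zeta=0$. Furthermore,
$$
\kappa(\theta)|\nabla\zeta|^2\simeq|\nabla W|^2,\qquad|\kappa(\theta)-\kappa(\theta_\infty)|\le C\sqrt{\kappa(\theta)}\,|W| .
$$
The second inequality follows from $\kappa\in C^1$ when $|\zeta|\le1$, and from (A2) otherwise. Thus the heat conduction integral is at least
$$
c\|\nabla W\|^2-C\gamma\|W\|\,\|\nabla W\| .
$$
Poincaré's inequality finishes the proof. ∎

The existence of a bounded absorbing set is due to Feireisl and Świerczewska-Gwiazda [FS23]. We prove the version for small $\gamma$ along their lines, in order to have constants that are uniform in the equilibrium.

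**Lemma 4.2** (Absorbing set). *Let $Y=1+\mathcal E$. If $\gamma$ is sufficiently small, then*
$$
\sqrt{Y(t')}\le\sqrt{Y(t)}+C(t'-t)\qquad\text{for }t'\ge t\ge0. \tag{4.4}
$$
*Moreover, there is a computable $A_0\ge1$ such that $Y(t_0)\le A_0$ at some time $t_0\le CY(0)$.*

*Proof.* Let $N=\int\rho^{5/3}$, so that $N\le CY$ by (2.6). Interpolation with the mass gives
$$
\|\rho\|_{6/5}^2+\|\rho\|_{3/2}\le C\sqrt N .
$$
By (4.1) and (4.2), the right side of (4.3) is at most $C\gamma(\sqrt Y+\mathcal D_1)$. For small $\gamma$ we obtain
$$
\frac d{dt}Y+c\,\mathcal D_1\le C\gamma\sqrt Y, \tag{4.5}
$$
which implies (4.4). Using $\int\rho|u|^2\le\|\rho\|_{3/2}\|u\|_6^2$, together with (2.6), (4.1) and (4.2), we also find
$$
Y\le C\big(1+N+\sqrt Y\,\mathcal D_1\big). \tag{4.6}
$$

Let $b=(1+\hat\rho)^{1/15}$ and $\Psi=\mathcal Bb$. By Lemma 2.3 and (2.5), $\Psi$ is admissible in Lemma 2.4. Uniformly in $L$,
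$$
\|b\|_{15}+\|\nabla\Psi\|_{15}+\|\Psi\|_\infty\le C .
$$
By the concavity of $T_L$, the coefficient of $\operatorname{div}u$ in (2.11) is bounded in modulus by $b$. Therefore
$$
\Big|\int\rho u\cdot\partial_t\Psi\Big|\le\|b\|_{15}\Big(\|u\|_6\|\nabla\Pi(\rho u)\|_{30/23}+\|\operatorname{div}u\|\,\|\Pi(\rho u)\|_{30/13}\Big)\le CN^{3/5}\mathcal D_1 .
$$
Here we used $W^{1,30/23}\subset L^{30/13}$ and $\|\rho u\|_{30/23}\le\|\rho\|_{5/3}\|u\|_6$.

The convective term in (2.12) obeys the same bound, because $\frac35+\frac13+\frac1{15}=1$. The viscous and force terms are at most $C(1+\mathcal D_1)$. Finally, $\overline b\int p\le CY$ and $|\int\rho u\cdot\Psi|\le C\sqrt Y$.

Fix $t\ge0$, and put
$$
A=Y(t),\qquad\xi=A^{-1/2}\int_t^{t+1}\mathcal D_1 .
$$
By (4.4), $Y\le CA$ on $(t,t+1)$. We integrate (2.12) over this interval and let $L\to\infty$. By Fatou's lemma and Jensen's inequality for the measure $\rho\,dx/M$,
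$$
\int_t^{t+1}N^{11/10}\le C\int_t^{t+1}\!\!\int\rho^{26/15}\le C\big(A+A^{11/10}\xi\big).
$$
With (4.4) and (4.6), this gives
$$
Y(t+1)\le C\int_t^{t+1}Y\le CA\big(A^{-1/11}+\xi^{10/11}+\xi\big).
$$
Thus there are $A_0\ge1$ and $\xi_0>0$ such that $Y(t+1)\le A/2$ whenever $A\ge A_0$ and $\xi\le\xi_0$. If instead $\xi>\xi_0$, then (4.5) gives
$$
Y(t+1)\le A-(c\xi_0-C\gamma)\sqrt A .
$$
For small $\gamma$, the function $Y$ therefore drops by a fixed positive amount over every unit interval at whose start it exceeds $A_0$. ∎

*Proof of Theorem 1.3.* Take $t_0$ from Lemma 4.2, or $t_0=0$ if $\mathcal E(0)\le A_0$. Let $(t_0,t_1)$ be the maximal interval on which $\mathcal E\le4A_0$. It is nonempty by (4.4). Theorem 1.4 applies there, with a constant $K$ that is independent of the solution and of $\gamma$.

By (2.6) and (4.2), $|\rho(s-s_\infty)|\le C(\Gamma^{1/2}+\Gamma^{3/4})$. Hence $\|\rho(s-s_\infty)\|_{4/3}\le C\sqrt{\mathcal E}$ on $(t_0,t_1)$. For small $\gamma$, (4.3) and (4.1) then yield
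$$
\frac d{dt}\mathcal E+c_1\mathcal D\le C\gamma\,\mathcal E .
$$
Choose $\gamma_0$ so small that all the preceding smallness conditions hold and Corollary 2.8 applies. We obtain
$$
\mathcal E(t)\le3e^{-\lambda_2(t-t_0)}\mathcal E(t_0)\le3A_0\qquad\text{on }(t_0,t_1).
$$
By (4.4), this is incompatible with $t_1<\infty$. So the estimate holds for all $t\ge t_0$.

If $t_0=0$, the proof is complete. Otherwise $\mathcal E(0)>A_0\ge1$ and $t_0\le CY(0)$. Then (4.4) bounds $\mathcal E$ on $[0,t_0]$ in terms of $\mathcal E(0)$, and the theorem follows after enlarging the prefactor. ∎

## 5. Summary, further applications and open problems

The estimate (1.8) reduces exponential equilibration to two properties: the hydrostatic states have positive heat capacity, and the temperature is determined by the density when the dissipation is small. We verified both for insulated containers and for walls with prescribed temperature. No pointwise bounds on the solution and no smallness of the force were needed.

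### 5.1. Further applications

The no-slip condition was used only through Korn's inequality and the validity of (1.3) up to the boundary. The corrector $\Phi$ vanishes on $\partial\Omega$, so it is also admissible under complete slip. Theorem 1.2 therefore holds for complete slip on every domain where $\|u\|_{W^{1,m}}\le C\|\mathbb Du\|_m$ is valid for tangential fields.

Theorem 1.3 also gives a uniqueness statement. Under its hypotheses, the rest state is the only stationary or time-periodic weak solution of the given mass.

### 5.2. Open problems

1. *What is the optimal rate?* Our constants are computable, but we do not expect them to be sharp. Lemma 2.5 in particular depends very badly on the size of the force.
2. *What happens for a perfect gas?* We used the radiation term and the growth $p\ge c\rho^{5/3}$ in an essential way. These also underlie the existence theory. Our results do not cover the law $p=\rho\theta$.
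3. *Can chemical reactions be included?* For reacting mixtures, (1.10) would have to be combined with the finite dimensional inequalities of [FT17, FT18].
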